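\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\T}{{\bf T}}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\mathrm{st}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\LARGE Stable $C^0$-Invariance of Higher Genus\\[4pt] Symplectic Invariants}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
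\end{center}

\section{Introduction}

This paper takes up the higher genus invariants of Ruan and Tian \cite{RT}. For a closed semi-positive symplectic manifold $V$, a class $A\in H_2(V,\Z)$ and $2g+k\ge3$, they counted solutions of an inhomogeneous Cauchy--Riemann equation to obtain the GW-invariant
$$\Psi^V_{(A,g,k)}:H_*(\Mb_{g,k},\Q)\times H_*(V,\Z)^k\to\Q .$$
Their main theorem states that this count is well defined and is an invariant of the symplectic structure. They used it to tell elliptic surfaces apart after multiplication by $S^2$. Semi-positivity was soon removed \cite{FO,LT,Ru,Si}. See \cite{HS,Hi} for a recent construction and its comparison with \cite{RT}, and \cite{AMS,BX} for refinements of the coefficients. In all these works the invariance is under symplectomorphisms and deformations. Our aim is to show that, in every genus and for every closed symplectic manifold, $\Psi^V$ is determined by much less.

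Let $V,V'$ be closed connected symplectic manifolds of the same dimension, and let $B(r)\subset\C^m$ be the open ball of radius $r$. We call a symplectic embedding $\Phi=(\Phi_1,\Phi_2):V\times B(r)\to V'\times\C^m$ an {\em $\eps$-embedding} if
\begin{equation}\label{control}
|\Phi_2(x,w)-w|\le\eps r\qquad\text{for all }(x,w).
\end{equation}

\medskip\noindent
{\bf Theorem A (Theorem \ref{main}).} {\it For $g\ge0$ and $m\ge1$ there is $\eps=\eps(g,m)>0$ with the following property. If $\Phi$ is an $\eps$-embedding of any radius, then $\phi=\Phi_1(\cdot,0):V\to V'$ is a homotopy equivalence, and
\begin{equation}\label{pres}
\Psi^{V'}_{(\phi_*A,g,k)}([K];\phi_*\alpha_1,\dots,\phi_*\alpha_k)=\Psi^V_{(A,g,k)}([K];\alpha_1,\dots,\alpha_k)
\end{equation}
for all $A$, $k$, $[K]$ and $\alpha_i$.}

\medskip
Invariance under a symplectomorphism $\phi$ is the case $\Phi=\phi\times\id$. In general nothing is assumed about $\Phi_1$ or about the derivatives of $\Phi_2$, and $\eps$ is independent of the manifolds, the class $A$ and the radius. Passing to a limit gives a statement for all genera at once.

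\medskip\noindent
{\bf Theorem B (Theorem \ref{limit}).} {\it Let $Y$ be any symplectic manifold. Suppose that a continuous map $V\times Y\to V'\times Y$ commutes with the projections to $Y$ and is a locally uniform limit of symplectic embeddings. Then its restriction to any fiber satisfies {\rm(\ref{pres})} in every genus.}

\medskip
Such a restriction is the reduction of a $C^0$-limit of symplectic maps. Humili\`ere, Leclercq and Seyfaddini \cite{HLS} asked which symplectic invariants a reduction of this kind must preserve, and treated a spectral capacity on tori.

Previous results on stabilization use the GW-invariants of the product. This is how \cite{RT} treats $V\times S^2$. In the same way, Hirschi and Wang \cite{HW} showed that two simply connected symplectic 4-manifolds have the same GW-invariants if their products with $(S^2)^m$ are deformation equivalent. That method does not give Theorem A. Maps which are constant in a factor $\C^m$, or in a torus of dimension $2m$, are obstructed, and the product only sees $\Psi^V$ multiplied by the Hodge class $\pm\lambda_g^m$. This class is zero for $g\ge1$ and $m\ge2$ \cite{Mu}. Nevertheless the product remembers all of $\Psi^V$.

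\medskip\noindent
{\bf Theorem C (Theorem \ref{tori}).} {\it Suppose that $b_1(V)=b_1(V')=0$, and let $\T,\T'$ be tori with constant symplectic forms. If $V\times\T$ and $V'\times\T'$ are symplectomorphic, then some homotopy equivalence $V\to V'$ satisfies {\rm(\ref{pres})} in every genus.}

\medskip
Thus the multiplicities of an elliptic surface can be read off from its product with a torus (Corollary \ref{elliptic}). Elliptic surfaces also show that (\ref{control}) cannot be dropped, and that Theorem C is not a consequence of the GW-invariants of the products.

\medskip\noindent
{\bf Proposition D (Proposition \ref{example}).} {\it There are simply connected symplectic 4-manifolds $X,X'$ with different genus one invariants such that:

{\rm(1)} For large $m$ and small $r$, some symplectic embedding $X\times B(r)\to X'\times\C^m$ is a homotopy equivalence.

{\rm(2)} For every torus $\T$ of dimension at least $4$, some diffeomorphism $X\times\T\to X'\times\T$ preserves the symplectic class, the Chern classes and all GW-invariants. The two products are not symplectomorphic.}

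\medskip
To prove Theorem A we cancel the obstruction. The inhomogeneous term translates $\C^m$ by a closed 1-form on the domain $C$, and the class of this form in $H^1(C,\mathcal O_C)\otimes\C^m$ becomes one of the unknowns. For either product structure the new equation counts curves in a fiber. To pass from one structure to the other, we must interpolate between Hamiltonians which are $C^0$-close, but whose mutual Poisson brackets are uncontrolled. We do this on a subset of the domain of very small area.

Several ingredients are borrowed. Enlarging the equation to remove an obstruction is the idea behind the family invariants of Bryan and Leung \cite{BL} and Lee \cite{Le}. The use of the curvature of a Hamiltonian connection follows Polterovich \cite{Po} and Entov \cite{En}. The local model in Proposition \ref{interp} is a form of the commutator trick of Hofer geometry \cite{EP}. The passage from small balls to large ones is the torus trick of Novikov and Kirby \cite{Ki}.

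Three stronger statements are not proved here. We do not know whether $\eps$ can be taken independent of $g$, or whether Theorem C holds for deformation equivalence. We also do not treat homeomorphisms $V\to V'$ which are limits of symplectic embeddings only locally on $V$.

Section 2 recalls the invariants and states the results. Section 3 is technical: it constructs the inhomogeneous terms and proves compactness. The statements of Section 2 are proved in Section 4, and Section 5 contains the applications to products with tori.

\section{Higher genus invariants and $\eps$-embeddings}

Throughout, $(V,\omega)$ and $(V',\omega')$ are closed, connected and of dimension $2n$. The standard form on $\C^m$ is $\omega_0$, and $m\ge1$. The virtual class of the space of stable maps gives a class
$$GW^V_{(A,g,k)}\in H_*(\Mb_{g,k}\times V^k,\Q),$$
and $\Psi^V_{(A,g,k)}([K];\alpha_1,\dots,\alpha_k)$ is its intersection number with $[K]\times\alpha_1\times\dots\times\alpha_k$. For semi-positive $V$ this is the invariant of \cite{RT}, by \cite[Theorem 6.3]{Hi}.

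\begin{definition}
The core of an $\eps$-embedding $\Phi$ is the map $\phi=\Phi_1(\cdot,0)$. An orientation preserving homotopy equivalence $\phi:V\to V'$ preserves $\Psi_{(A,g,k)}$ if
$$(\id\times\phi^k)_*GW^V_{(A,g,k)}=GW^{V'}_{(\phi_*A,g,k)}.$$
\end{definition}

By Poincar\'e duality, this is equivalent to (\ref{pres}).

\begin{lemma}\label{core}
Let $\Phi$ be an $\eps$-embedding of radius $r$, with $\eps\le1/8$. For $2\eps r<r'<r$,
\begin{equation}\label{sandwich}
V'\times B(r'-\eps r)\subset\Phi(V\times B(r'))\subset V'\times B(r'+\eps r).
\end{equation}
The core is an orientation preserving homotopy equivalence which preserves the symplectic class and the Chern classes.
\end{lemma}

\begin{proof}
The set on the left is connected. It meets the open set in the middle, and it misses the frontier $\Phi(V\times\partial B(r'))$ of that set. This gives the first inclusion, and the second is clear. Hence
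$$V'\times B(3r/8)\subset\Phi(V\times B(r/2))\subset V'\times B(5r/8)\subset\Phi(V\times B(3r/4)).$$
Both composites of two consecutive inclusions are homotopy equivalences, so the middle inclusion is one too. The other assertions hold because $\Phi$ is an open symplectic embedding.
\end{proof}

\begin{theorem}\label{main}
There is $\eps=\eps(g,m)>0$ such that the core of every $\eps$-embedding preserves $\Psi_{(A,g,k)}$ for all $A$ and all $k$ with $2g+k\ge3$.
\end{theorem}

\begin{theorem}\label{limit}
Let $Y$ be a symplectic manifold, and let $F:V\times Y\to V'\times Y$ be a locally uniform limit of symplectic embeddings, of the form $F(x,y)=(F_y(x),y)$. Then each $F_y$ is a homotopy equivalence preserving every $\Psi_{(A,g,k)}$.
\end{theorem}

Both theorems will be reduced to the following special case, in which the ball is large compared with the area of $A$.

\begin{proposition}\label{large}
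There are $r_1,\eps_1>0$, depending only on $g$ and $m$, such that the core of every $\eps_1$-embedding of radius $r_1$ preserves $\Psi_{(A,g,k)}$ whenever $\omega(A)\le1$.
\end{proposition}

The proofs are given in Section 4. We now describe the equation that they use.

Put $k_0=3$ if $g=0$, and $k_0=1$ if $g\ge1$. Let $\M=\Mb_{g,k_0}$, with universal curve $\U\to\M$. We regard both as compact complex orbifolds. A {\em chart} is a versal family $\mathcal C\to S$, with the action of the automorphism group of its central fiber. Objects on $\M$ and $\U$ are given in charts and are invariant. If $\Sigma$ is a connected nodal curve of genus $g$ with marked points $x_1,\dots,x_k$, where $k\ge k_0$, we write $\st:\Sigma\to C$ for the stabilization that keeps only the first $k_0$ points. Its fibers are connected.

Let $(W,\Omega)$ be a symplectic manifold. Our conventions are $\Omega(X_F,\cdot)=dF$ and $\{F,G\}=\Omega(X_F,X_G)$. A {\em Hamiltonian form} on a manifold is a 1-form $H=\sum F_i\,ds_i$ with values in $C^\infty(W)$. Its curvature is
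\begin{equation}\label{curv}
R_H=\sum_{i<j}\big(\{F_i,F_j\}-\partial_iF_j+\partial_jF_i\big)\,ds_i\wedge ds_j .
\end{equation}
Curvature commutes with pull-back. We say that $H$ {\em generates} a family $\rho_s$ of symplectomorphisms if $\partial_i\rho=X_{F_i}\circ\rho$. In that case $R_H$ is locally constant on $W$, because the mixed derivatives of $\rho$ agree.

Let $H$ be a Hamiltonian form on $C$ vanishing near the nodes. Let $J$ be a family of $\Omega$-compatible almost complex structures parametrized by $C$. We pull both back to $\Sigma$ by $\st$. A {\em stable $(J,H)$-map} is a solution $u:\Sigma\to W$ of
\begin{equation}\label{CR}
(du-X_H(u))^{0,1}=0
\end{equation}
such that every component on which both $\st$ and $u$ are constant has at least three special points. In a holomorphic coordinate $s_1+is_2$, the equation gives
\begin{align*}
|\partial_1u-X_{F_1}|^2\,ds_1\wedge ds_2&=\Omega(\partial_1u-X_{F_1},\partial_2u-X_{F_2})\,ds_1\wedge ds_2\\
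&=u^*\Omega+d(H(u))+R_H(u).
\end{align*}
The integral of the left side is the energy $\mathcal E(u)$. Therefore
\begin{equation}\label{energy}
\mathcal E(u)=\int_\Sigma u^*\Omega+\int_\Sigma R_H(u).
\end{equation}

We need the virtual class for finite dimensional families of such equations. Let $P$ be the closed disc bundle of a Hermitian orbibundle over $\M$. Let $(J^t_e,H^t_e)$ be data as above on the curve under $e\in P$, depending smoothly on $t\in[0,1]$, on $e$ and on the point of $\U$. Let $\mu^t:W\to\C^m$ be a smooth family of maps. Denote by $\X$ the space of triples $(t,e,u)$, up to isomorphism, in which $u$ is a stable $(J^t_e,H^t_e)$-map in a fixed homology class and
\begin{equation}\label{pin}
\mu^t(u(x_1))=0 .
\end{equation}
Let $\X_t$ be its slice at $t$. Gromov's graph construction turns (\ref{CR}), in each chart, into the holomorphic curve equation for a family of almost complex structures on $\mathcal C\times W$. We quote the following standard facts about such families; see \cite{FO,LT,FOOO}, and \cite{LO} for the version with parameters.

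\medskip\noindent
{\bf (V)} {\it If the maps in $\X$ have bounded energy and lie in a compact subset of $W$, then $\X$ is compact. Suppose also that $e$ never lies in $\partial P$. Then a choice of obstruction spaces gives $\X$ a canonically oriented Kuranishi structure with boundary $\X_1-\X_0$. The virtual classes of $\X_0$ and $\X_1$ do not depend on the obstruction spaces, and they have the same image in $H_*(\Mb_{g,k}\times W^k,\Q)$.}

\medskip
Virtual classes are needed even when $V$ is semi-positive, since $V\times\C^m$ need not be.

\section{Inhomogeneous terms and compactness}

This section has two parts. The first concerns only the universal curve, and fixes constants which depend only on $g$ and $m$. The second joins the equations of the two product structures by a compact family. A reader who accepts Propositions \ref{interp} and \ref{apriori} can go on to Section 4.

Let $E\to\M$ be the orbibundle with fibers $E_C=H^1(C,\mathcal O_C)\otimes\C^m$. Fix Hermitian metrics on $E$ and $\U$. For a $\C^m$-valued 1-form $\theta$, put $\theta^*\omega_0=\frac i2\sum_j\theta_j\wedge\bar\theta_j$.

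\begin{lemma}\label{forms}
There is a smooth family of complex linear maps $e\mapsto\theta_e$ from $E_C$ to the closed $\C^m$-valued 1-forms on $C$ such that:

{\rm(1)} all $\theta_e$ are supported in a compact set $\mathcal K\subset\U$ containing no node;

{\rm(2)} $\theta_e^{0,1}$ represents $e$;

{\rm(3)} $\int_C\theta_e^*\omega_0\le0$.
\end{lemma}

\begin{proof}
It suffices to treat $m=1$. Let $Z(C)$ be the space of closed complex 1-forms vanishing near the nodes, and put $Q(\theta)=\int_C\theta^*\omega_0$. By Serre duality, the class $\pi(\theta)\in H^1(C,\mathcal O_C)$ of $\theta^{0,1}$ is the functional $\sigma\mapsto\int\sigma\wedge\theta$ on sections of the dualizing sheaf.

On the normalization $\tilde C$, write $\theta=a+\bar b+df$ with $a,b$ holomorphic. Then $Q(\theta)=\|a\|^2-\|b\|^2$. If $\pi(\theta)=0$, pairing with $b$ shows that $b=0$. So $Q\ge0$ on $\ker\pi$, and $Q$ is convex on every fiber of $\pi$. It follows that the linear right inverses of $\pi$ which satisfy (3) form a convex set.

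This set is not empty. To see this, it suffices to show that $\pi$ is onto on the subspace $\{a=0\}$. Suppose that $\sigma$ annihilates this subspace. Take $\theta=df$, where $f$ is constant near each preimage of a node, with arbitrary values there. This shows that $\sigma$ has no residues, so it is holomorphic on $\tilde C$. Next take $\theta\in Z(C)$ cohomologous to $\bar\sigma$ on $\tilde C$. This gives $\sigma=0$.

A chart around $C$ is smoothly trivial away from the nodes. We use a trivialization to transport a right inverse satisfying (3) to the nearby fibers, extending the forms by zero. They stay closed and $Q$ does not change. Their classes still span $H^1(\mathcal O)$ near the central fiber, so a linear change of the parameter $e$ restores (2). Finally, average over the group of the chart and patch finitely many charts by a partition of unity on $\M$. Convexity preserves (3).
\end{proof}

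On a curve with a non-separating node, equality can occur in (3) with $e\ne0$. The energy alone will therefore not bound $e$. We shall bound it by comparing primitives of $\theta_e$ along different paths from $x_1$.

Given a point $z$ of a stable curve $C_0$, join $x_1$ to $z$ by an embedded piecewise smooth arc. Take a compact connected neighborhood of the arc, inside a contractible open neighborhood. Pull both back to a small chart around $C_0$ by the map that collapses the vanishing cycles, and restrict the first to a compact neighborhood in the base. We obtain a compact set $T$ inside an open set $\hat U$. Each nonempty fiber of $T$ is connected and contains $x_1$. The first homology of a fiber of $\hat U$ is generated by vanishing cycles, near which $\theta_e$ is zero. Hence there is a smooth function $f_e$ on $\hat U$, linear in $e$, with
$$df_e=\theta_e\ \text{ on each fiber},\qquad f_e(x_1)=0 .$$
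Choose a compact neighborhood $T'$ of $T$ and an open set $U$ with $T'\subset U\Subset\hat U$.

Fix finitely many such data for which the interiors of the sets $T$ cover $\U$. An isomorphism of a curve $C$ with a fiber of one of these charts will be called an {\em arm} of $C$. An arm $a$ gives subsets $T_a\subset T'_a\subset U_a$ of $C$ and primitives $f^a_e$. The sets $T_a$ cover $C$, and the number of arms of $C$ is uniformly bounded.

\begin{lemma}\label{arms}
There are constants $N,\Lambda\ge1$ such that the following hold for all $C$ and $e\in E_C$.

{\rm(1)} For each arm $a$, the functions $f^b_e-f^a_e$ on the sets $T'_a\cap U_b$, for all arms $b$, take at most $N$ values altogether.

{\rm(2)} $|e|\le\Lambda\max_{a,b}\sup_{T_a\cap T_b}|f^a_e-f^b_e|$.
\end{lemma}

\begin{proof}
(1) The fiber product over $\U$ of two of the sets $\hat U$ is a family of open nodal curves. The difference of the two primitives is locally constant on its fibers. The part lying over $T'\times\overline U$ is compact, so it is covered by finitely many open sets with connected fibers.

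(2) Replace the sets $T$ by their interiors. The maximum in (2) then becomes a lower semicontinuous homogeneous function on $E$. If it vanishes at $e$, then $\theta_e$ is the differential of a continuous function on $C$, and $e=0$ by Lemma \ref{forms}(2). So it has a positive lower bound on the unit sphere bundle.
\end{proof}

\begin{lemma}\label{mono}
There is a constant $D_0$ with the following property. Let $\st:\Sigma\to C$ be as in Section 2, let $a$ be an arm of $C$, and let $I\subset\R$ be closed. Let $v:\st^{-1}(T'_a)\to\C^m$ be continuous. Suppose that on the set where $\operatorname{dist}(|v|,I)<1$, the map $v$ is holomorphic and has area at most $2$. Then $I\cap|v|(\st^{-1}T_a)$ has measure at most $D_0$.
\end{lemma}

\begin{proof}
Choose $r_0\in(0,1)$ so that, in each of our charts, the closed $r_0$-neighborhood of $T$ lies in the interior of $T'$. Choose points $z_1,\dots,z_l\in\st^{-1}T_a$ for which the numbers $|v(z_i)|$ form a maximal $2r_0$-separated subset of $I\cap|v|(\st^{-1}T_a)$.

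The open balls of radius $r_0$ in $\mathcal C\times\C^m$ centered at $(\st(z_i),v(z_i))$ are disjoint. The map $(\st,v)$ is holomorphic and proper over each of them. It is not constant on the connected component of the preimage through $z_i$, since that component would then be open and closed in $\Sigma$. By the monotonicity lemma, the area in each ball is at least a uniform constant $c>0$. The total is at most $\operatorname{area}(C)+2$, which is uniformly bounded. This bounds $l$, and the measure in question is at most $4r_0l$.
\end{proof}

We now fix
\begin{equation}\label{const}
R_1=D_0+3,\qquad D=1+D_0+N(2R_1+4),\qquad M=2\Lambda D+1 .
\end{equation}
Let $P=\{e\in E:|e|\le M\}$. Let $\U_P$ be the space of pairs $(e,z)$, where $e\in P$ and $z$ is a point of the curve under $e$. Choose $R$ so that $|f^a_e|+D\le R$ on $U_a$, for all arms and all $e\in P$. Define subsets of $\U_P\times\C^m$ by
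\begin{align*}
\A&=\{(e,z,w): z\in T'_a\text{ and }|w-f^a_e(z)|\le R_1\text{ for some arm }a\},\\
\B&=\{(e,z,w): z\in U_a\text{ and }|w-f^a_e(z)|<R_1+1\text{ for some arm }a\}.
\end{align*}
Then $\A$ is compact, $\B$ is open, and $\A\subset\B\subset\{|w|<R-1\}$.

In the second part of this section, $\Phi:V\times B(R+2)\to W=V'\times\C^m$ is a symplectic embedding. Let $\mu:W\to\C^m$ be the projection, and let $\mu'$ be the second component of $\Phi^{-1}$. We assume that
\begin{equation}\label{delta}
|\mu-\mu'|\le\delta\le1\quad\text{on the image of }\Phi .
\end{equation}
By (\ref{sandwich}), this image contains $\{|\mu|\le R\}$. Let $\A_W\subset\B_W\subset\U_P\times W$ be the preimages of $\A$ and $\B$ under $\id\times\mu$.

The function $h_\xi=\omega_0(\xi,\cdot)$ on $\C^m$ generates translation in the direction $\xi$, and $\{h_\xi,h_{\xi'}\}=\omega_0(\xi,\xi')$. Choose compatible almost complex structures $J$ on $V$ and $J'$ on $V'$. The two product structures give the data
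$$J_0=J'\oplus i,\quad H_0=\omega_0(\theta_e,\mu),\qquad\qquad J_1=\Phi_*(J\oplus i),\quad H_1=\omega_0(\theta_e,\mu').$$
Since $\theta_e$ is closed, $R_{H_0}=\theta_e^*\omega_0$.

\begin{proposition}\label{interp}
There is $\delta\in(0,1]$, depending only on $g$ and $m$, such that for every $\Phi$ satisfying {\rm(\ref{delta})} there is a smooth family $(J^t_e,H^t_e)$, with $t\in[0,1]$ and $e\in P$, for which:

{\rm(1)} $(J^t,H^t)=(J_0,H_0)$ for $t=0$, and for all $t$ outside a compact subset of $\B_W$;

{\rm(2)} $(J^1,H^1)=(J_1,H_1)$ near $\A_W$;

{\rm(3)} $\int_C\sup_W|R_{H^t_e}-\theta_e^*\omega_0|\le1$ for all $t$ and $e$.
\end{proposition}

\begin{proof}
Take a cut-off function $\kappa$ with compact support in $\B_W$ which equals $1$ near $\A_W$. Let $g_i$ be the metric of $J_i$. Define $J^t$ to be the compatible structure obtained from $(1-t\kappa)g_0+t\kappa g_1$ by polar decomposition. It remains to construct $H^t$.

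\smallskip
{\em Step 1: local models.} Let $y=(e,z)\in\U_P$ with $z\in\mathcal K$. We can choose a neighborhood $O$ of $y$, a compact set $L\subset\C^m$, a function $\beta\in C_c^\infty(\C^m)$ and $d>0$ such that:
\begin{itemize}
\item $L$ contains the fibers of $\A$ over $O$;
\item $\beta=1$ on the $5d$-neighborhood of $L$;
\item the $5d$-neighborhood of $\supp\beta$ lies in every fiber of $\B$ over $O$.
\end{itemize}
For $|\xi|\le d$, let $\tau_\xi$ be translation by $\xi$, let $\psi_\xi$ be the time-one map of $\beta h_\xi$, and put $\lambda_\xi=\tau_\xi\psi_\xi^{-1}$. The family $\psi_\xi$ is generated by the Hamiltonian form $\Gamma$ on the $\xi$-ball given by
$$\Gamma_\xi(\dot\xi)=\int_0^1(\beta h_{\dot\xi})\circ\psi_{s\xi}^{-1}\,ds .$$
These functions are supported in $\supp\beta$. On the $3d$-neighborhood of $L$, we have $\Gamma_\xi(\dot\xi)=h_{\dot\xi}+\text{const}$ and $\lambda_\xi^{-1}=\id$. Outside the $d$-neighborhood of $\supp\beta$, we have $\lambda_\xi^{-1}=\tau_{-\xi}$.

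Let these maps act on $W$ through the second factor. Put $\psi'_\xi=\Phi(\id\times\psi_\xi)\Phi^{-1}$, extended by the identity. It is generated by $\Gamma\circ\mu'$, extended by zero. Recall that if $F$ and $F'$ generate $\rho$ and $\rho'$, then $F+F'\circ\rho^{-1}$ generates $\rho\rho'$. Applying this to $\tau_\xi=\lambda_\xi\psi_\xi$, and then to $\lambda_\xi\psi'_\xi$, we find that the latter family is generated by
\begin{equation}\label{model}
G=\omega_0(d\xi,\mu)+(\Gamma\circ\mu'-\Gamma\circ\mu)\circ\lambda_\xi^{-1}.
\end{equation}

Suppose that $\delta\le d$. Then $G=\omega_0(d\xi,\mu')$ where $\mu$ is within $d$ of $L$. Also $G=\omega_0(d\xi,\mu)$ where $\mu$ is farther than $3d$ from $\supp\beta$. Because $G$ generates a family of symplectomorphisms, its curvature is constant on $W$. Hence it equals the curvature of $\omega_0(d\xi,\mu)$ everywhere.

Shrink $O$ so that it is uniformized by a product, in which the fibers are unit discs with coordinate $\zeta$, $|\zeta|$ is invariant, and $\zeta(y)=0$. Let $f$ be the fiberwise primitive of $\theta_e$ vanishing at $\zeta=0$. We may assume that $|f|<d$ and that $df$ is bounded on $O$. The Hamiltonian form $H_y=f^*G$ then satisfies
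\begin{equation}\label{local}
R_{H_y}=\theta_e^*\omega_0,\qquad\sup_W|H_y-H_0|\le c_y\delta .
\end{equation}
The inequality follows from (\ref{delta}) and (\ref{model}), and $c_y$ involves only $df$ and the Lipschitz constant of $\Gamma$. Over $O$, we have $H_y=H_1$ near $\A_W$, and $H_y-H_0$ is supported in $\B_W$. Finally, $H_y$ vanishes wherever $\theta_e$ does.

\smallskip
{\em Step 2: patching.} Choose finitely many such neighborhoods $O_1,\dots,O_l$, centered at $y_1,\dots,y_l$. Choose invariant compactly supported functions $\chi_i$ on their bases, with values in $[0,1]$, so that the sets $\{|\zeta_i|^2<1/4,\ \chi_i=1\}$ cover $\{(e,z):z\in\mathcal K\}$. None of the choices made so far involves $V$, $V'$ or $\Phi$.

Let $\varphi$ be a smooth nondecreasing function which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $0<\eta\le1/4$, put
$$\gamma_i=\varphi\Big(\frac{t\chi_i/2-|\zeta_i|^2}{\eta}\Big),\qquad b_i=\gamma_i\prod_{j>i}(1-\gamma_j),\qquad H^t=H_0+\sum_ib_i(H_{y_i}-H_0).$$
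All $\gamma_i$ vanish at $t=0$, and $\sum b_i=1$ over $\mathcal K$ at $t=1$. Away from $\mathcal K$, all the Hamiltonian forms are zero. This proves (1) and (2).

Let $Z\subset C$ be the set where some $\gamma_i$ lies strictly between $0$ and $1$. On each disc, $\gamma_i$ is a monotone function of the radius. So there is a constant $c_1$, independent of $\eta$, $t$, $e$ and $\Phi$, with
$$\sum_i\int_C|db_i|\le c_1,\qquad\operatorname{area}(Z)\le c_1\eta .$$
Outside $Z$, every $db_i$ vanishes, and at most one $b_i$ is nonzero, in which case it equals $1$. There $R_{H^t}=\theta_e^*\omega_0$ by (\ref{local}).

On $Z$, formula (\ref{curv}) gives
$$R_{H^t}=\theta_e^*\omega_0-\sum_idb_i\wedge(H_{y_i}-H_0)+\Upsilon .$$
Here $\Upsilon$ is a polynomial in the $b_i$, whose coefficients are derivatives and Poisson brackets of $H_0$ and the $H_{y_i}$. It contains no derivative of any $b_i$, and it vanishes outside a compact subset of $W$. Thus $|\Upsilon|\le c(\Phi)$, independently of $\eta$. By (\ref{local}),
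$$\int_C\sup_W|R_{H^t}-\theta_e^*\omega_0|\le c_1\delta\max_ic_{y_i}+c_1c(\Phi)\eta .$$
Choose $\delta\le1$ smaller than the finitely many numbers $d$, and so small that the first term is at most $1/2$. This choice depends only on $g$ and $m$. Given $\Phi$, choose $\eta$ so that the second term is at most $1/2$.
\end{proof}

We also interpolate between the conditions $\mu(u(x_1))=0$ and $\mu'(u(x_1))=0$. Take a cut-off function $\beta_0$ on $\C^m$ which equals $1$ on $B(2)$ and is supported in $B(3)$. Put
$$\mu^t=\mu+t\beta_0(\mu)(\mu'-\mu).$$
The zeros of $\mu^t$ lie in $\{|\mu|\le1\}$, and $\mu^1=\mu'$ near that set.

Let $\phi$ be the core of $\Phi$, and let $A\in H_2(V,\Z)$. Let $\X$ be the moduli space of Section 2 for the data $(J^t_e,H^t_e,\mu^t)$ and the class $\phi_*A\in H_2(V',\Z)=H_2(W,\Z)$.

\begin{proposition}\label{apriori}
Suppose that $\omega(A)\le1$. Every $(t,e,u)\in\X$ satisfies
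$$\mathcal E(u)\le2,\qquad|\mu\circ u|\le R,\qquad|e|<M .$$
If $t=1$, then also $(e,\st(z),u(z))\in\A_W$ for all $z\in\Sigma$.
\end{proposition}

\begin{proof}
The energy bound follows from (\ref{energy}), Lemma \ref{forms}(3) and Proposition \ref{interp}(3).

Fix an arm $a$ with $T_a\ne\emptyset$, and put $v=\mu\circ u-f^a_e\circ\st$ on $\st^{-1}(T'_a)$. Let $w_1,\dots,w_N$ list the values given by Lemma \ref{arms}(1). If $(e,\st(z),u(z))\in\B_W$, then $|v(z)-w_j|<R_1+1$ for some $j$. Let $I$ be the set of real numbers whose distance from every $|w_j|$ is at least $R_1+2$. Where $\operatorname{dist}(|v|,I)<1$, the graph of $u$ is therefore outside $\B_W$. There equation (\ref{CR}) says that $v$ is holomorphic, and the area of $v$ is at most $\mathcal E(u)$. So Lemma \ref{mono} applies.

The set $\st^{-1}T_a$ is connected and contains $x_1$, and $|v(x_1)|\le1$. Thus $|v|(\st^{-1}T_a)$ is an interval which meets $[0,1]$. Its part in $I$ has measure at most $D_0$, and its part outside $I$ has measure at most $N(2R_1+4)$. By (\ref{const}),
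$$|\mu\circ u-f^a_e\circ\st|\le D\qquad\text{on }\st^{-1}T_a .$$
This holds for every arm, so $|\mu\circ u|\le R$. It also gives $|f^a_e-f^b_e|\le2D$ on $T_a\cap T_b$. Lemma \ref{arms}(2) now yields $|e|\le2\Lambda D<M$.

Finally, let $t=1$. We know that $u$ lies in the image of $\Phi$, so we can put $v'=\mu'\circ u-f^a_e\circ\st$. Where $|v'|<R_1-1=D_0+2$, we have $|v|<R_1$, and the graph of $u$ lies in $\A_W$. There $v'$ is holomorphic, with area at most $\mathcal E(u)$, by Proposition \ref{interp}(2). Apply Lemma \ref{mono} to $v'$ with $I=(-\infty,D_0+1]$. Since $v'(x_1)=0$, the interval $|v'|(\st^{-1}T_a)$ cannot reach $D_0+1$. Hence the graph of $u$ over $\st^{-1}T_a$ lies in $\A_W$. These sets cover $\Sigma$.
\end{proof}

\section{Proof of Proposition \ref{large} and Theorems \ref{main}, \ref{limit}}

We first identify the two ends of $\X$, which proves Proposition \ref{large}. We then remove the restriction on the area.

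\begin{lemma}\label{ends}
Suppose that $\omega(A)\le1$ and $k\ge k_0$. Then $\X_0$ is the space of stable $J'$-holomorphic maps to $V'\times\{0\}$ in the class $\phi_*A$. Likewise, $\X_1$ is the image under $\Phi$ of the space of stable $J$-holomorphic maps to $V\times\{0\}$ in the class $A$. Both identifications preserve virtual classes.
\end{lemma}

\begin{proof}
At $t=0$, write $u=(u_1,w)$. Equations (\ref{CR}) and (\ref{pin}) say that $u_1$ is $J'$-holomorphic and that $(w,e)$ lies in the kernel of the complex linear operator
\begin{equation}\label{linear}
(w,e)\longmapsto\big(\bar\partial w-\st^*\theta_e^{0,1},\ w(x_1)\big).
\end{equation}
Stabilization induces an isomorphism $H^1(C,\mathcal O_C)\cong H^1(\Sigma,\mathcal O_\Sigma)$. By Lemma \ref{forms}(2), the operator (\ref{linear}) is therefore bijective for every domain $\Sigma$. Thus $e=0$ and $w=0$, which identifies $\X_0$.

For the same reason, we may use for $\X_0$ the obstruction spaces of the moduli space of stable maps to $V'$. These depend only on $u_1$ and take values in $TV'$. The thickened equation still forces $e=0$ and $w=0$, so the Kuranishi charts coincide. The orientations coincide because (\ref{linear}) is complex linear.

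At $t=1$, the graph of every solution lies in $\A_W$, by Proposition \ref{apriori}. Near $\A_W$, the map $\Phi^{-1}$ carries our equation to the same split equation on $V\times\C^m$. Conversely, for a stable map $u_1$ to $V$, the graph of $\Phi(u_1,0)$ with $e=0$ lies in $\A_W$, so it is a solution. The homology classes correspond because $\phi$ is a homotopy equivalence. The argument for $t=0$ now applies to $\X_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Take $r_1=R+2$ and $\eps_1=\delta/r_1$, with $\delta$ from Proposition \ref{interp}. Note that $\eps_1\le1/8$.

Suppose first that $k\ge k_0$. By Proposition \ref{apriori}, the statement (V) applies to $\X$. Project the resulting equality from $W^k$ to $(V')^k$. By Lemma \ref{ends}, it becomes
$$(\id\times\phi^k)_*GW^V_{(A,g,k)}=GW^{V'}_{(\phi_*A,g,k)}.$$

The only remaining case is $k=0$, $g\ge2$. Let $\pi:\Mb_{g,1}\to\Mb_{g,0}$ be the forgetful map. The fundamental class axiom \cite{RT,Hi} gives
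$$\Psi^V_{(A,g,1)}([K];[V])=\Psi^V_{(A,g,0)}(\pi_*[K]),$$
and similarly for $V'$. Since $\pi_*$ is onto in rational homology, this case follows from the case $k=1$.
\end{proof}

We shall use the following rescaling. If $\Phi$ is an $\eps$-embedding of radius $r$, then
\begin{equation}\label{scale}
(x,w)\longmapsto\big(\Phi_1(x,sw),\ s^{-1}\Phi_2(x,sw)\big)
\end{equation}
is an $\eps$-embedding of radius $r/s$ for the forms $s^{-2}\omega$ and $s^{-2}\omega'$. It has the same core, and the rescaled forms have the same GW-invariants. The next lemma enlarges the radius without changing the forms.

\begin{lemma}\label{unroll}
There are $c_m,C_m>0$ such that, given an $\eps$-embedding with $\eps\le c_m$, there are $C_m\eps$-embeddings of arbitrarily large radius between the same symplectic manifolds, whose cores are homotopic to the original one.
\end{lemma}

\begin{proof}
By (\ref{scale}), we may assume that the radius is $1$. Write $\zeta=q+ip\in\C^m$, and put $a=1/(12m)$. The formula
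$$\varpi(\zeta)_j=\sqrt{2(a-p_j)}\,e^{iq_j}$$
defines a symplectic covering map from $\{|p|<a/2\}$ onto an open subset of $B(1/2)$. Its deck group is $2\pi\Z^m$. By periodicity, there are $c,C>0$ with the following property. For $|p|\le a/4$, the local inverse $\varsigma_\zeta$ of $\varpi$ through $\zeta$ is defined and $C$-Lipschitz on the ball of radius $c$ about $\varpi(\zeta)$.

For $\eps<c$, define
$$\tilde\Phi(x,\zeta)=\big(\Phi_1(x,\varpi(\zeta)),\ \varsigma_\zeta(\Phi_2(x,\varpi(\zeta)))\big)$$
on $V\times\{|p|<a/4\}$. This is a local symplectomorphism which moves the second coordinate by at most $C\eps$. Since $\Phi$ is injective, two points with the same image differ by a deck transformation, of length at most $2C\eps$. So $\tilde\Phi$ is injective if $C\eps<\pi$.

Now conjugate $\tilde\Phi$ by the linear symplectic map $(q,p)\mapsto(q/s,sp)$, with $s\ge1$. The result is defined on $V\times B(sa/4)$, and it moves the second coordinate by at most $sC\eps$. It is therefore a $(4C\eps/a)$-embedding. Its core $\Phi_1(\cdot,\varpi(0))$ is homotopic to $\phi$.
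\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\eps=\min(1/8,c_m,\eps_1/C_m)$. Given $A$, Lemma \ref{unroll} provides an $\eps_1$-embedding of radius $sr_1$, with $s^2\ge\omega(A)$, whose core is homotopic to $\phi$. Rescale it by (\ref{scale}) and apply Proposition \ref{large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Choose a Darboux ball $B(2r)\subset Y$ centered at $y$, and fix $g$. A sufficiently close approximation to $F$ restricts on $V\times B(r)$ to an $\eps(g,m)$-embedding. Its core is uniformly close to $F_y$, hence homotopic to it. The conclusion follows from Lemma \ref{core} and Theorem \ref{main}.
\end{proof}

\section{Stabilizing by tori}

In this section, tori carry constant symplectic forms, and products carry product forms.

\begin{theorem}\label{tori}
Suppose that $b_1(V)=b_1(V')=0$, and let $F:V\times\T\to V'\times\T'$ be a symplectomorphism. Then the first component of $F|_{V\times\{0\}}$ is a homotopy equivalence which preserves the symplectic class, the Chern classes and every $\Psi_{(A,g,k)}$.
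\end{theorem}

\begin{proof}
Comparing first Betti numbers, we see that the tori have the same dimension $2m$. The maximal free abelian covers of the two products are $V\times\C^m$ and $V'\times\C^m$. So $F$ lifts to a symplectomorphism $\tilde F$ between them. The lift is equivariant for an isomorphism of lattices, which extends to a real linear automorphism $L$ of $\C^m$. The function $\tilde F_2(x,w)-Lw$ is periodic, hence bounded.

We claim that $L$ is symplectic. By the K\"unneth formula, $F^*[\omega']=[\omega]+b$, where $b=[\omega_{\T}]-L^*[\omega_{\T'}]\in H^2(\T,\R)$. Since $[\omega']^{n+1}=0$, the component $(n+1)[\omega]^nb$ of $([\omega]+b)^{n+1}$ vanishes. Thus $b=0$, which proves the claim.

Therefore $(\id\times L^{-1})\tilde F$ is symplectic and moves the second coordinate by a bounded amount. For any $\eps>0$, its restriction to $V\times B(r)$ is an $\eps$-embedding when $r$ is large. Apply Lemma \ref{core} and Theorem \ref{main}.
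\end{proof}

Let $E(d)_{p,q}$ be the simply connected elliptic surface of Euler number $12d$ with multiplicities $p,q$. We take $d\ge2$ and coprime $1\le p<q$. The following facts are standard \cite{GS}. The class of a general fiber is $pq\,f$, with $f$ primitive, and the canonical class is dual to $(dpq-p-q)f$. The complex structure can be chosen so that all fibers are irreducible and the multiple fibers are smooth when reduced. We use any symplectic form that tames this complex structure.

\begin{corollary}\label{elliptic}
If $E(d)_{p,q}\times\T$ and $E(d)_{p',q'}\times\T'$ are symplectomorphic, then $(p,q)=(p',q')$.
\end{corollary}

\begin{proof}
We count multiple fibers, as in \cite[Section 5]{RT}. A holomorphic curve in a class $jf$ lies in fibers. So there is none for $0<j<p$. For $j=p$, the only one is the reduced fiber of multiplicity $q$. Its normal bundle is a nontrivial torsion line bundle, so it is a regular curve of genus one. Hence $p$ is the least $j>0$ with $\Psi_{(jf,1,1)}\ne0$.

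The equivalence of Theorem \ref{tori} preserves $c_1$. It therefore preserves $f$ and the positive integer $dpq-p-q$. It also preserves the genus one invariants, so $p=p'$. Then $q=q'$.
\end{proof}

\begin{proposition}\label{example}
The surfaces $X=E(2)_{1,8}$ and $X'=E(2)_{2,3}$ carry symplectic forms with the properties stated in Proposition D.
\end{proposition}

\begin{proof}
The canonical classes are dual to $7f$ and $7f'$. So $f$ and $f'$ are primitive characteristic vectors of square zero in odd unimodular lattices of signature $(3,19)$. By Wall \cite{W1,W2}, some isometry takes $f$ to $f'$, and it is induced by an h-cobordism. The resulting homotopy equivalence $h:X\to X'$ preserves the Chern classes. By the proof of Corollary \ref{elliptic}, $\Psi^X_{(f,1,1)}\ne0$ and $\Psi^{X'}_{(f',1,1)}=0$.

We next match the symplectic classes. Let $c'$ be a K\"ahler class on $X'$. Then $h^*c'$ is positive on the fibers of $X$. Since these are irreducible, $h^*c'$ is represented near each fiber by a multiple of a K\"ahler form. By the patching argument of Thurston and Gompf \cite{Go}, $h^*c'+s\,PD(f)$ contains a taming symplectic form $\omega$ when $s$ is large. The class $c'+s\,PD(f')$ contains a K\"ahler form $\omega'$, and $h^*[\omega']=[\omega]$.

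For large $m$, the map $(h,0):X\to X'\times\C^m$ is homotopic to an embedding, and its differential is then homotopic through monomorphisms to a symplectic monomorphism. Gromov's h-principle in codimension at least four \cite[Theorem 12.1.1]{EM} deforms it to a symplectic embedding. The normal bundle has trivial Chern classes. Since $X$ is a 4-manifold, this bundle is trivial. The symplectic neighborhood theorem now gives (1).

For (2), multiply the h-cobordism by $\T$. The Whitehead group of a free abelian group vanishes, so the s-cobordism theorem gives a diffeomorphism homotopic to $h\times\id$. It preserves the symplectic class and the Chern classes.

It remains to compare the GW-invariants of the products. Those of $\T$ vanish in nonzero classes, because $\T$ deforms to a complex torus without curves. In the zero class they vanish in positive genus, because $\lambda_g^m=0$ for $m\ge2$. The genus zero invariants of $X$ and $X'$ vanish in nonzero classes for dimension reasons, since their canonical classes are nef. By the product formula \cite{HS}, the only nonzero invariants of either product have genus zero and class zero. These are given by the cup product, so the diffeomorphism preserves them. The products are not symplectomorphic, by Corollary \ref{elliptic}.
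\end{proof}

\end{document}
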